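\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}

\title[A Bourgain--Chang theorem in almost every characteristic]{A Bourgain--Chang theorem in almost every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Bourgain--Chang sum-product theorem in $\F_p$ for almost all primes $p$. Given $b \in \N$ and $\eps>0$, there is $k \in \N$ such that, for all $p$ outside a set with counting function $x^{o(1)}$, every $A \subseteq \F_p$ with $|A| \leq \exp((\log p)^{1/2-\eps})$ satisfies
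\[ |kA| + |A^{(k)}| \gg_{b,\eps} |A|^b. \]
For almost all $p$ we also obtain an Elekes--R\'onyai theorem and a unit equation bound for sets with $|A \cdot A| \leq K|A|$, with polynomial dependence on $K$, in the range $|A| \leq p^{c/(\log 2K)^{1+\eps}}$. All of these follow from a theorem that lifts a polynomially dense part of any set with small doubling to characteristic zero. The proof combines entropy inequalities, covering arguments and the arithmetic B\'ezout theorem.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the sum-product phenomenon in positive characteristic. For a finite subset $A$ of a field and $k \in \N$, put
\[ kA = \{a_1 + \dots + a_k : a_i \in A\} \quad \text{and} \quad A^{(k)} = \{a_1 \cdots a_k : a_i \in A\}. \]
Erd\H{o}s and Szemer\'edi \cite{ES} asked whether one of these sets must have size $|A|^{k-o(1)}$. For real sets the answer is no: Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} found examples in which both have size at most $|A|^{O(\log k/\log\log k)}$. What survives is \emph{unbounded expansion}, the assertion that for every $b$ there is some $k$ for which
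\begin{equation} \label{bc}
|kA| + |A^{(k)}| \gg_b |A|^b .
\end{equation}
This was proved for integers by Bourgain and Chang \cite{BC}, and a shorter proof was given in \cite{PZ}. Building on work of Chang \cite{Ch09}, Mudgal \cite{Mu} deduced it for real numbers from the weak polynomial Freiman--Ruzsa conjecture, which Gowers, Green, Manners and Tao \cite{GGMT} then proved. Harrison, Mudgal and Schmidt \cite{HMS} extended it to complex numbers and to other algebraic groups.

These arguments use either unique factorisation or the subspace theorem, and neither tool is available in $\F_p$. The sum-product estimates there, beginning with \cite{BKT}, have exponents below $2$; see \cite{MS}, for example. One can transport very small subsets of $\F_p$ to $\C$. Reversing a result of Vu, Wood and Wood \cite{VWW}, Grosu \cite{Gr} did so for sets of size about $\log\log\log p$. Kerr, Mello and Shparlinski \cite{KMS} reached much larger sets, but under the assumption that $|A+A|/|A|$ is bounded. We know of no version of \eqref{bc} for general subsets of $\F_p$ whose size exceeds every power of $\log p$. Our main result gives one for almost all primes.

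\begin{theorem} \label{main}
Let $b \in \N$ and $0<\eps<1/2$. There exist $k \in \N$ and a set $\mathcal{P}$ of primes with
\[ |\mathcal{P} \cap [1,x]| \ll_{b,\eps} \exp((\log x)^{1-\eps}) \qquad (x \geq 2) \]
such that for every prime $p \notin \mathcal{P}$ and every $A \subseteq \F_p$ with $|A| \leq \exp((\log p)^{1/2-\eps})$, we have
\[ |kA| + |A^{(k)}| \gg_{b,\eps} |A|^b . \]
\end{theorem}

The number $k$ is independent of $p$ and $A$, and one exceptional set serves for all $A$ at once. One expects \eqref{bc} to hold for every prime and all $|A| \leq p^{c(b)}$. Theorem \ref{main} falls short of this in two ways: we cannot remove $\mathcal{P}$, and our range for $|A|$ is smaller.

As in characteristic zero, \eqref{bc} is a consequence of a statement about arbitrary subsets of sets with few products. Call $F \in \F[x_1,\dots,x_n]$ \emph{non-degenerate} if the exponent vectors of its monomials span $\Q^n$. Examples are $x_1 + \dots + x_n$ and $(x_1+u)\cdots(x_n+u)$ with $u \neq 0$. Mudgal \cite{Mu} showed that over $\C$ these are exactly the polynomials with $|F(A,\dots,A)| \gg_{F,K} |A|^n$ whenever $|A\cdot A| \leq K|A|$. The dependence on $K$ in \cite{Mu} is quasipolynomial, and \cite{GGMT} makes it polynomial; see \cite{HMS}. We prove the corresponding estimate in positive characteristic. In the next three theorems, the excluded primes depend only on the numerical parameters.

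\begin{theorem} \label{er}
Let $d,n \in \N$ and $\eps>0$. There is $C = C(d,n,\eps)$ such that, for any $N,K \geq 2$, the following holds for all but at most $N^{C(\log 2K)^{1+\eps}}$ primes $p$. Let $\F$ be a field of characteristic $p$, let $F \in \F[x_1,\dots,x_n]$ be non-degenerate of degree at most $d$, and let $A \subseteq \F^\times$ satisfy $|A| \leq N$ and $|A\cdot A| \leq K|A|$. Then every $X \subseteq A$ satisfies
\[ |F(X,\dots,X)| \geq K^{-C}|X|^n . \]
Moreover, after $O_{d,n}(|X|^{n-1})$ points are deleted from $X^n$, the polynomial $F$ takes each value at most $K^C$ times.
\end{theorem}

Summing over powers of two $N$ and $K$, we see that the conclusion holds for all but $O(x^{1/2}(\log x)^2)$ primes $p \leq x$ throughout the range $2|A| \leq p^{c/(\log 2K)^{1+\eps}}$, where $c = c(d,n,\eps)>0$. For bounded $K$, the bound $N^{O(1)}$ on the number of excluded primes has the right shape, because $A = \F_p^\times$ rules out all large $p \leq N$ when $n \geq 2$.

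Theorem \ref{er} rests on a substitute for the subspace theorem. A solution of
\begin{equation} \label{unit}
c_1 z_1 + \dots + c_l z_l = 1
\end{equation}
is \emph{non-degenerate} if no non-empty subsum of the left side vanishes.

\begin{theorem} \label{sub}
Let $l \in \N$ and $\eps>0$. There is $C = C(l,\eps)$ such that, for any $N,K \geq 2$, the following holds for all but at most $N^{C(\log 2K)^{1+\eps}}$ primes $p$. If $\F$ has characteristic $p$, if $c_1,\dots,c_l \in \F^\times$, and if $A \subseteq \F^\times$ satisfies $|A| \leq N$ and $|A \cdot A| \leq K|A|$, then \eqref{unit} has at most $K^C$ non-degenerate solutions in $A^l$.
\end{theorem}

Behind these results is a lifting theorem. An integer polynomial is \emph{$D$-simple} if its number of variables, its degree and the sum of the absolute values of its coefficients are all at most $D$. A \emph{$D$-lift} of a finite set $V \subseteq \F$ is a map $\iota : V \to \C$ such that, for every $D$-simple $f$ and all $v_1,\dots,v_D \in V$,
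\[ f(v_1,\dots,v_D) = 0 \quad \text{if and only if} \quad f(\iota(v_1),\dots,\iota(v_D)) = 0 . \]
When $D \geq 2$, such a map is injective and sends non-zero elements to non-zero elements.

\begin{theorem} \label{lift}
Let $D \in \N$ and $\eps>0$. There is $C = C(D,\eps)$ such that, for any $N,K \geq 2$, the following holds for all but at most $N^{C(\log 2K)^{1+\eps}}$ primes $p$. Let $\F$ have characteristic $p$, and let $A \subseteq \F$ satisfy $1 \leq |A| \leq N$. Suppose that either
\begin{enumerate}
\item[(i)] $|A+A| \leq K|A|$, or
\item[(ii)] $0 \notin A$ and $|A \cdot A| \leq K|A|$.
\end{enumerate}
Then there is $B \subseteq A$ with $|B| \geq K^{-C}|A|$ such that $S \cup W$ has a $D$-lift for every $W \subseteq \F$ with $|W| \leq D$. Here $S = B-B$ in case (i), and $S = B/B$ in case (ii).
\end{theorem}

Discarding the primes that divide certain resultants is a classical device; see \cite{KS, DOSS, KMS}. With one variable for each element of $A$, it would discard $\exp(O(N\log N))$ primes, which permits only sets of size about $\log p$. We show instead that every failure to lift is witnessed by a system of $O((\log 2K)^{1+\eps})$ equations in comparably many variables.

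It is essential that $B$ has density $K^{-O(1)}$, since $K$ is a fixed power of $|A|$ in the proof of Theorem \ref{main}. Raghavan's recent form of Freiman's theorem \cite{Ra} gives density $K^{-O(\log\log K)}$, which is trivial in that regime. We therefore rework his entropy argument with a constant weight in place of one of size $1/\log\log K$. This gives polynomial density, at the price of the $\eps$ in our exponents.

The paper is arranged as follows. Section 2 treats sets with small doubling in an arbitrary abelian group. Section 3 collects the results that we quote. In Section 4 we count exceptional primes and prove Theorem \ref{lift}. Theorems \ref{er} and \ref{sub} are deduced in Section 5. Section 6 contains the proof of Theorem \ref{main} and an application to sets with few sums.

\textbf{Notation.} The expressions $X \ll_z Y$, $Y \gg_z X$ and $X = O_z(Y)$ all mean that $|X| \leq CY$ for some $C$ depending only on $z$. Logarithms are natural. Random variables take finitely many values, and $\HH$ is Shannon entropy. We write $\|f\|$ for the sum of the absolute values of the coefficients of a polynomial $f$. The dimension of a ring is its Krull dimension.

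\section{Properties of sets with small doubling}

In this section all sets and random variables lie in an abelian group, written additively. If $U,V,W$ are independent, then $\HH(U+V) \geq \HH(U)$, and the Kaimanovich--Vershik inequality \cite{KV} states that
\begin{equation} \label{kv}
\HH(U+V+W) + \HH(V) \leq \HH(U+V) + \HH(V+W).
\end{equation}
We also use the identities
\begin{equation} \label{mi}
\begin{split}
\HH(U+V) - \HH(V) &= \HH(U) - \HH(U \mid U+V) \\
&= \sum_x \PP(U=x)\, \mathrm{KL}(x+V \,\|\, U+V),
\end{split}
\end{equation}
where $\mathrm{KL}$ is the Kullback--Leibler divergence.

Our first lemma finds a random variable whose iterated sums grow slowly. The proof adapts \cite[\S3]{Ra}, which in turn uses the fibring inequality of \cite{GGMT}.

\begin{lemma} \label{ent}
Let $0<\eta \leq 1$ and $\mu = (2^\eta-1)/4$. If $A$ is finite and non-empty with $|A+A| \leq K|A|$, then there is an $A$-valued random variable $X$ with the following property. Writing $h_n$ for the entropy of the sum of $n$ independent copies of $X$, we have
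\[ h_1 \geq \log|A| - \mu^{-1}\log K \quad \text{and} \quad h_n \leq h_1 + \mu^{-1}(2n)^{\eta}\log K \quad (n \geq 1). \]
\end{lemma}

\begin{proof}
For independent $X$ and $Y$, put
\[ \delta(X,Y) = \HH(X+Y) - \tfrac12 \HH(X) - \tfrac12 \HH(Y) \geq 0 . \]
By compactness, we may choose independent $A$-valued $X$ and $Y$ that minimise
\[ \delta(X,Y) + \mu\big(2\log|A| - \HH(X) - \HH(Y)\big). \]
Uniform variables give this expression a value at most $\log K$. Hence $\delta(X,Y) \leq \log K$, and the stated lower bound for $h_1$ holds.

Let $P_n$ and $Q_n$ be sums of $n$ copies of $X$ and $Y$ respectively, all copies being independent of each other and of $X,Y$. Define
\[ \delta_n = \delta(P_n,Q_n) \quad \text{and} \quad u_n = \HH(P_n) + \HH(Q_n) - \HH(X) - \HH(Y). \]
With $T = X+Y+P_n+Q_n$, the chain rule gives
\begin{align*}
\HH(X+Y) + \HH(P_n+Q_n) &= \HH(T) + \HH(X+Y \mid T) \\
&\geq \HH(T) + \HH(X+Y \mid X+P_n,\, Y+Q_n).
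\end{align*}
Conditionally on the values of $X+P_n$ and $Y+Q_n$, the variables $X$ and $Y$ remain independent and $A$-valued. We apply minimality to each conditioned pair and average. By \eqref{mi}, this gives
\[ \HH(X+Y \mid X+P_n,\, Y+Q_n) \geq \HH(X+Y) - (\tfrac12+\mu)(u_{n+1}-u_n). \]
Since $T$ has the law of $P_{n+1}+Q_{n+1}$, the last two displays show that $\delta_{n+1} - \delta_n \leq \mu(u_{n+1}-u_n)$. As $u_1 = 0$, it follows that
\begin{equation} \label{dn}
\delta_n \leq \delta_1 + \mu u_n .
\end{equation}

Next apply \eqref{kv} with $V = Q_n$ and with $U,W$ copies of $P_n$. We obtain
\[ \HH(P_{2n}) \leq 2\HH(P_n+Q_n) - \HH(Q_n) = \HH(P_n) + 2\delta_n , \]
and the same holds with $P$ and $Q$ exchanged. Together with \eqref{dn}, this yields $u_{2n} \leq (1+4\mu)u_n + 4\delta_1$, or equivalently
\[ u_{2n} + \delta_1/\mu \leq 2^\eta (u_n + \delta_1/\mu). \]
Thus $u_{2^i} \leq 2^{i\eta}\mu^{-1}\log K$ for all $i \geq 0$. Choosing $i$ with $n \leq 2^i < 2n$, we have $h_n - h_1 \leq u_n \leq u_{2^i}$, which completes the proof.
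\end{proof}

We now pass from entropy to a set of polynomial growth. The use of Pinsker's inequality follows \cite[\S4]{Ra}. The last step is Chang's covering argument \cite{Ch02}, in the manner of Sanders \cite{Sa}.

\begin{lemma} \label{growth}
Let $0<\eps \leq 1/3$ and $K \geq 2$. There is a number $\Delta = \Delta(\eps,K)$ satisfying $100 \leq \Delta \ll_\eps (\log 2K)^{1+\eps}$ with the following property. Every finite non-empty $A$ with $|A+A| \leq K|A|$ has a subset $B$ with $|B| \geq K^{-O_\eps(1)}|A|$ such that $S = B-B$ satisfies
\[ |kS| \leq (3k)^{3\Delta}|A| \qquad (k \geq 1). \]
\end{lemma}

\begin{proof}
Apply Lemma \ref{ent} with $\eta = \eps/4$, keeping the notation $X$, $\mu$, $h_n$ and $P_n$. Put
\[ L = \log 2K, \qquad n = \lceil (2000L/\mu)^4 \rceil, \qquad \Delta = 100\, n^{\eta} L/\mu . \]
Then $100 \leq \Delta \ll_\eps L^{1+\eps}$. Since $3\eta \leq 1/4$, we also have $\Delta^3 \leq n/8000$. Lemma \ref{ent} gives $h_{n+1} - h_1 \leq \Delta/50$. The differences $h_{i+1}-h_i$ are non-increasing by \eqref{kv}, so $h_{n+1}-h_n \leq \Delta/n$.

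Let $B$ consist of those $x$ in the support of $X$ for which
\[ \mathrm{KL}(x+P_n \,\|\, X+P_n) \leq 2\Delta/n . \]
By \eqref{mi} and Markov's inequality, $\PP(X \in B) \geq 1/2$. Therefore
\[ h_1 \leq \log 2 + \tfrac12 \log|B| + \tfrac12\log|A|, \]
and so
\begin{equation} \label{Bbig}
\log(|A|/|B|) \leq 2L/\mu \leq \Delta/50 .
\end{equation}
In particular, $B$ has the required size.

For $x \in B$, Pinsker's inequality bounds the total variation distance between $x+P_n$ and $X+P_n$ by $(\Delta/n)^{1/2}$. Put $\ell = \lceil 10\Delta \rceil$. By the triangle inequality, for every $z \in \ell S$ the total variation distance between $z+P_n$ and $P_n$ is at most
\[ 2\ell (\Delta/n)^{1/2} \leq 22(\Delta^3/n)^{1/2} \leq 1/4 . \]

Let $U$ be uniform on $A$ and independent of everything else, and set $W = P_n+U$. No value of $W$ has probability greater than $1/|A|$. Moreover, \eqref{kv} shows that
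\[ \HH(W) \leq \HH(X+U) + h_n - h_1 \leq \log|A+A| + \Delta/50 \leq \log|A| + \Delta/10 . \]
By Markov's inequality, the set
\[ E = \{ w : \PP(W=w) \geq e^{-\Delta/5}/|A| \} \]
satisfies $\PP(W \in E) \geq 1/2$. Hence $\PP(z+W \in E) \geq 1/4$ for all $z \in \ell S$. The sum of these probabilities over all $z$ in the group equals $|E|$, which is at most $e^{\Delta/5}|A|$. Using \eqref{Bbig}, we conclude that
\begin{equation} \label{lS}
|\ell S| \leq 4e^{\Delta/5}|A| \leq e^{\Delta}|B| \leq e^{\Delta}|S| .
\end{equation}

Now choose a longest sequence $t_1,\dots,t_q \in 3S$ such that the $2^q$ sets
\[ S + \sum_{i \in I} t_i \qquad (I \subseteq \{1,\dots,q\}) \]
are pairwise disjoint. There is no such sequence of length $\lfloor 2\Delta \rfloor$, since the resulting sets would lie in $\ell S$ and contradict \eqref{lS}. Thus $q < 2\Delta$. Let $T$ be the set of sums $\sum a_i t_i$ with $a_i \in \{-1,0,1\}$. No element of $3S$ can be appended to our sequence, so $3S \subseteq 2S+T$. By induction,
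\[ kS \subseteq (k+2)S \subseteq 2S + kT . \]
Therefore $|kS| \leq e^{\Delta}|A|(2k+1)^{2\Delta} \leq (3k)^{3\Delta}|A|$.
\end{proof}

Polynomial growth means that a few elements generate $S$ up to division by small integers.

\begin{lemma} \label{gen}
In the setting of Lemma \ref{growth}, suppose that $|A| \leq N$, and put $M = \lceil \Delta N^{1/\Delta} \rceil$. Then there exist $y_1,\dots,y_r \in S$ with $r \leq 20\Delta$ such that every $s \in S$ satisfies a relation
\begin{equation} \label{rel}
m s = a_1 y_1 + \dots + a_r y_r, \qquad 1 \leq m \leq M, \quad |a_i| \leq M,
\end{equation}
with integer coefficients.
\end{lemma}

\begin{proof}
Suppose that $y_1,\dots,y_r \in S$ and that the sums $\sum a_i y_i$ with $0 \leq a_i \leq M$ are distinct, where $r \geq 1$. These sums lie in $(Mr)S$, so $M^r \leq (3Mr)^{3\Delta}N$. Write $\rho = r/\Delta$. Since $N \leq M^{\Delta}$ and $100 \leq \Delta \leq M$, we get $M^{\rho} \leq M^{10}\rho^3$, which forces $\rho \leq 20$.

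Take a longest such sequence, which may be empty. Appending any $s \in S$ creates two equal sums. The coefficients of $s$ in these sums must differ, and subtracting gives \eqref{rel}.
\end{proof}

\section{Preparatory lemmata}

We first recall the Pl\"unnecke--Ruzsa inequality and Ruzsa's covering lemma; both are in \cite{TV}.

\begin{lemma} \label{pr}
Let $A$ and $B$ be finite non-empty subsets of an abelian group.
\begin{enumerate}
\item[(i)] If $|A+A| \leq K|A|$, then $|kA - lA| \leq K^{k+l}|A|$ for all $k,l \geq 0$.
\item[(ii)] If $|A+B| \leq K|B|$, then $A \subseteq T+B-B$ for some $T$ with $|T| \leq K$.
\end{enumerate}
\end{lemma}

In characteristic zero we rely on two deep results. The first is the weak polynomial Freiman--Ruzsa theorem of \cite{GGMT}.

\begin{lemma} \label{pfr}
If $A \subseteq \Z^n$ is finite and $|A+A| \leq K|A|$ with $K \geq 2$, then some $A' \subseteq A$ with $|A'| \geq K^{-O(1)}|A|$ has affine dimension $O(\log K)$. The implied constants are absolute.
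\end{lemma}

The second is the refinement by Amoroso and Viada \cite{AV} of a theorem of Evertse, Schlickewei and Schmidt \cite{ESS}.

\begin{lemma} \label{av}
If $\Gamma \leq \C^\times$ has rank $r$ and $c_1,\dots,c_l \in \C^\times$, then \eqref{unit} has at most $(8l)^{4l^4(l+lr+1)}$ non-degenerate solutions in $\Gamma^l$.
\end{lemma}

These combine to give the complex analogue of Theorem \ref{sub}. The deduction is well known (compare \cite{Ch09, Mu, HMS}), and we include it for convenience.

\begin{lemma} \label{cx}
If $E \subseteq \C^\times$ is finite and $|E \cdot E| \leq K|E|$ with $K \geq 2$, then for any $c_1,\dots,c_l \in \C^\times$, equation \eqref{unit} has at most $K^{O_l(1)}$ non-degenerate solutions in $E^l$.
\end{lemma}

\begin{proof}
We may assume that $E$ is non-empty. Let $\pi$ be the quotient map from the group generated by $E$ to its maximal torsion-free quotient, which we identify with $\Z^n$. Let $E_0$ be a largest fibre of $\pi$ in $E$. By Lemma \ref{pr}(i),
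\[ |\pi(E)+\pi(E)|\,|E_0| \leq |E^{(3)}| \leq K^3|E| \leq K^3|\pi(E)|\,|E_0| . \]
Lemmata \ref{pfr} and \ref{pr}(ii) now cover $\pi(E)$ by $K^{O(1)}$ cosets of a subgroup of rank $O(\log K)$. Taking preimages, we cover $E$ by $K^{O(1)}$ cosets of a group $\Gamma \leq \C^\times$ of the same rank. For each choice of $l$ cosets, we absorb their representatives into the coefficients $c_i$ and apply Lemma \ref{av}.
\end{proof}

To count primes we use the Faltings height $h(Z)$ of an integral closed subscheme $Z$ of $\PP^\nu_{\Z}$, taken with respect to the Fubini--Study metric. Call $Z$ \emph{horizontal} if it dominates $\operatorname{Spec}\Z$, and in that case let $\deg Z$ be the degree of its generic fibre. The following properties can be found in Bost, Gillet and Soul\'e \cite[\S3]{BGS}.

\begin{lemma} \label{ht}
Let $Z$ be an integral closed subscheme of $\PP^\nu_\Z$.
\begin{enumerate}
\item[(i)] We have $h(Z) \geq 0$ and $h(\PP^\nu_\Z) \leq \nu^2$.
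\item[(ii)] If $Z$ lies in the fibre over a prime $p$, then $h(Z) \geq \log p$.
\item[(iii)] Suppose that $Z$ is horizontal, and that $g$ is an integer form of degree $\delta$ that does not vanish identically on $Z$. Then the irreducible components of $Z \cap \{g=0\}$ have total height at most
\[ \delta\, h(Z) + (\deg Z)\log\|g\| , \]
and the horizontal components have total degree at most $\delta \deg Z$.
\end{enumerate}
\end{lemma}

Finally, we need two standard facts about a domain $R$ that is finitely generated over $\Z$. Its dimension is the transcendence degree of its fraction field over the prime field, increased by one if the characteristic is zero. If $0 \neq f \in R$, then every prime ideal $P$ that is minimal over $(f)$ satisfies $\dim R/P = \dim R - 1$.

\section{Estimates for exceptional primes}

Let $g_1,\dots,g_u \in \Z[x_1,\dots,x_\nu]$. We call a prime $p$ \emph{exceptional} for this sequence if there are prime ideals
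\[ (0) = Q_0 \subseteq Q_1 \subseteq \dots \subseteq Q_u \]
such that each $Q_i$ is minimal over $Q_{i-1} + (g_i)$, while $Q_{u-1} \cap \Z = (0)$ and $p \in Q_u$. We allow $Q_i = Q_{i-1}$, which happens when $g_i \in Q_{i-1}$.

\begin{lemma} \label{exc}
Let $\delta \geq 2$ be an integer such that $\deg g_i \leq \delta$ and $\|g_i\| \leq \delta$ for all $i$. Then at most $2\delta^u(\nu^2+u)$ primes are exceptional for $g_1,\dots,g_u$.
\end{lemma}

\begin{proof}
Homogenise each $g_i$ to a form of degree exactly $\delta$. Put $\mathcal{Z}_0 = \{\PP^\nu_\Z\}$. Given $\mathcal{Z}_{i-1}$, let $\mathcal{Z}_i$ be the set of irreducible components of the schemes $Z \cap \{g_i=0\}$, as $Z$ runs over the horizontal members of $\mathcal{Z}_{i-1}$. If $g_i$ vanishes on $Z$, the only such component is $Z$ itself.

By Lemma \ref{ht} and induction, the horizontal members of $\mathcal{Z}_i$ have total degree at most $\delta^i$. The total height $H_i$ of all members of $\mathcal{Z}_i$ satisfies
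\[ H_0 \leq \nu^2 \quad \text{and} \quad H_i \leq \delta H_{i-1} + \delta^{i-1}\log\delta . \]
Hence $H_u \leq \delta^u(\nu^2+u)$.

If $p$ is exceptional, with corresponding ideals $Q_i$, then the closure in $\PP^\nu_\Z$ of the subscheme defined by $Q_i$ belongs to $\mathcal{Z}_i$ for each $i$. In particular, some member of $\mathcal{Z}_u$ lies over $p$, and it contributes at least $\log p \geq \log 2$ to $H_u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
We may assume that $\eps \leq 1/3$. We may also assume that $K \leq N$, since every set of size at most $N$ has doubling at most $N$. It suffices to prove the theorem with $3\eps$ in place of $\eps$ in the exponent. Take $\Delta$ and $M$ from Lemmata \ref{growth} and \ref{gen}. Implied constants in this proof may depend on $D$ and $\eps$.

\emph{The excluded primes.} Let $\rho,\sigma,t$ be non-negative integers with
\[ \rho \leq 20\Delta + D, \qquad \sigma \leq D(\rho+1), \qquad 1 \leq t \leq \rho+1 . \]
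Call a sequence $g_1,\dots,g_\sigma,f_1,\dots,f_t$ in $\Z[\xi_1,\dots,\xi_\rho,\zeta_1,\dots,\zeta_\sigma]$ \emph{admissible} if it has the following two properties.
\begin{enumerate}
\item[(a)] Each $g_j$ has one of the forms
\[ m\zeta_j - \sum_{i} a_i \xi_i \qquad \text{or} \qquad \zeta_j^m \prod_{a_i<0} \xi_i^{-a_i} - \prod_{a_i>0} \xi_i^{a_i}, \]
where $1 \leq m \leq M$ and $|a_i| \leq M$.
\item[(b)] Each $f_j$ arises by substituting variables, possibly with repetition, into a $D$-simple polynomial.
\end{enumerate}
Let $\mathcal{E}$ consist of the primes up to $M$ together with all primes that are exceptional for some admissible sequence.

We have $\rho,\sigma,t \ll \Delta \leq M$, so there are $\exp(O(\Delta^2\log M))$ admissible sequences. Lemma \ref{exc} applies to each with $\delta = (\rho+1)M+D$, and it gives $\exp(O(\Delta\log M))$ exceptional primes per sequence. Recalling the value of $M$ and that $K \leq N$, we find that
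\[ \log|\mathcal{E}| \ll \Delta^2\log M \ll \Delta\log N + \Delta^2\log\Delta \ll (\log 2K)^{1+3\eps}\log N . \]

\emph{Reduction to finding a prime ideal.} Fix $p \notin \mathcal{E}$, and let $\F$ and $A$ be as in the theorem. Apply Lemmata \ref{growth} and \ref{gen} in the additive or the multiplicative group of $\F$, as appropriate, to obtain $B$, $S$ and $y_1,\dots,y_r$. Given $W$, put
\[ V = S \cup W, \qquad Y = \{y_1,\dots,y_r\} \cup W, \qquad \rho = |Y| \leq 20\Delta+D . \]
Let $R = \Z[x_v : v \in V]$ and $R_0 = \Z[x_y : y \in Y]$. Let $\mathfrak{m}$ be the kernel of the homomorphism $R \to \F$ sending $x_v$ to $v$. This is a prime ideal with $\mathfrak{m} \cap \Z = p\Z$. Let $\mathcal{S}$ be the set of all elements of $\mathfrak{m}$ of the form $f(x_{v_1},\dots,x_{v_D})$ with $f$ a $D$-simple polynomial.

It is enough to find a prime ideal $P$ of $R$ such that
\begin{equation} \label{goal}
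\mathcal{S} \subseteq P \subseteq \mathfrak{m} \quad \text{and} \quad p \notin P .
\end{equation}
Indeed, the fraction field of $R/P$ is then finitely generated and of characteristic zero, so it embeds in $\C$. Let $\iota(v)$ be the image of $x_v$. The two inclusions in \eqref{goal} give the two implications in the definition of a $D$-lift.

\emph{A short chain of prime ideals.} For each $s \in V \setminus Y$, relation \eqref{rel} provides a polynomial $g_s \in \mathfrak{m}$ of one of the forms in (a). In either case
\[ g_s = \alpha_s x_s^{e_s} - \beta_s, \qquad \alpha_s,\beta_s \in R_0, \quad e_s \geq 1 . \]
Moreover $\alpha_s \notin \mathfrak{m}$. In the additive case this holds because $\alpha_s = m \leq M < p$, and in the multiplicative case because the $y_i$ are non-zero. Put $\alpha = \prod_s \alpha_s$.

Choose a prime ideal $P_0 \subseteq \mathfrak{m}$ that is minimal over the ideal generated by all the $g_s$. The ring $R[1/\alpha]/(g_s : s \in V\setminus Y)$ is a finite free $R_0[1/\alpha]$-module. By going down, $P_0 \cap R_0 = (0)$. Consequently $p \notin P_0$ and $\dim R/P_0 = \rho+1$.

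Suppose that $P_i \subseteq \mathfrak{m}$ has been defined, that $p \notin P_i$, and that $\mathcal{S} \not\subseteq P_i$. We then pick $f_{i+1} \in \mathcal{S} \setminus P_i$ and a prime ideal $P_{i+1} \subseteq \mathfrak{m}$ that is minimal over $P_i + (f_{i+1})$. Since $\dim R/P_i = \rho+1-i$, this process stops at some $P_t$ with $t \leq \rho+1$. If $p \notin P_t$, then $P = P_t$ satisfies \eqref{goal}. So assume that $p \in P_t$, in which case $t \geq 1$ and $P_{t-1} \cap \Z = (0)$. We shall show that $p \in \mathcal{E}$, which is a contradiction.

\emph{Discarding unused variables.} Let $s_1,\dots,s_\sigma$ be the elements of $V \setminus Y$ whose variables occur in $f_1,\dots,f_t$, so that $\sigma \leq Dt$. Put
\[ R' = R_0[x_{s_1},\dots,x_{s_\sigma}] \quad \text{and} \quad P_i' = P_i \cap R' . \]
Each $P_i$ contains every $g_s$ and does not contain $\alpha$. Hence the fraction field of $R/P_i$ is algebraic over that of $R'/P_i'$, and so
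\[ \dim R'/P_i' = \rho+1-i . \]
The ideal $P'_{i+1}$ contains $P_i'$ and $f_{i+1}$, whereas $f_{i+1} \notin P_i'$. As the dimension drops by exactly one, $P'_{i+1}$ is minimal over $P_i' + (f_{i+1})$.

Also, $P_0'$ is minimal over $(g_{s_1},\dots,g_{s_\sigma})$. To see this, note that $P'_0 \cap R_0 = (0)$ and that $R'[1/\alpha]/(g_{s_1},\dots,g_{s_\sigma})$ is integral over $R_0[1/\alpha]$. In an integral extension there are no strict inclusions between prime ideals with the same contraction.

Starting from $Q_0 = (0)$, choose in turn prime ideals $Q_j \subseteq P_0'$ of $R'$, with $Q_j$ minimal over $Q_{j-1} + (g_{s_j})$. The minimality of $P_0'$ gives $Q_\sigma = P_0'$. The chain
\[ Q_0 \subseteq \dots \subseteq Q_\sigma = P_0' \subseteq P_1' \subseteq \dots \subseteq P_t' \]
shows that $p$ is exceptional for $g_{s_1},\dots,g_{s_\sigma},f_1,\dots,f_t$. After the variables are renamed this sequence is admissible, so $p \in \mathcal{E}$.
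\end{proof}

\section{Proofs of Theorems \ref{er} and \ref{sub}}

We begin with the unit equation.

\begin{proof}[Proof of Theorem \ref{sub}]
We may assume that $A$ is non-empty. Apply case (ii) of Theorem \ref{lift} with $D = 2l+2$, and let $p$ be a prime that is not excluded there. We obtain $B \subseteq A$ with $|B| \geq K^{-C_0}|A|$, where $C_0 = C_0(l,\eps)$, and we put $S = B/B$. By Lemma \ref{pr},
\[ |S \cdot S| \leq K^4|A| \leq K^{C_0+4}|S| , \]
and $A \subseteq T \cdot S$ for some $T \subseteq \F^\times$ with $|T| \leq K^{C_0+1}$.

Fix $t_1,\dots,t_l \in T$, and put $w_i = c_it_i$. Let $\iota$ be a $D$-lift of $S \cup \{w_1,\dots,w_l\}$. Since $x_1x_2 - x_3x_4$ is $D$-simple, the set $E = \iota(S) \subseteq \C^\times$ satisfies $|E| = |S|$ and $|E\cdot E| = |S \cdot S|$. The polynomial $x_1x_{l+1} + \dots + x_lx_{2l} - 1$ and all of its subsums are also $D$-simple. Thus $\iota$ maps the non-degenerate solutions of
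\[ w_1 s_1 + \dots + w_l s_l = 1 \qquad (s_i \in S) \]
injectively to non-degenerate solutions of an equation \eqref{unit} in $E^l$. By Lemma \ref{cx}, there are at most $K^{O_{l,\eps}(1)}$ of these. Summing over the $|T|^l$ choices of $t_1,\dots,t_l$ finishes the proof.
\end{proof}

The passage from linear equations to polynomial images is due to Mudgal \cite[\S4]{Mu}, and it works over any field.

\begin{proof}[Proof of Theorem \ref{er}]
We exclude the primes arising from Theorem \ref{sub} with parameters $N^d$ and $K^{2d}$, for each $l \leq \binom{n+d}{d}$. Their number is at most $N^{O_{d,n,\eps}((\log 2K)^{1+\eps})}$.

We may assume that $X$ is non-empty. The set $E = A^{(d)}$ has $|E| \leq N^d$, and $|E\cdot E| \leq K^{2d}|E|$ by Lemma \ref{pr}(i). Write
\[ F(\mathbf{x}) = F(\mathbf{0}) + \sum_{i=1}^{l} c_i \mathbf{x}^{\mathbf{v}_i}, \]
where the $c_i$ are non-zero and the $\mathbf{v}_i$ are distinct non-zero exponent vectors. Let $\mathcal{G}$ be the set of $\mathbf{a} \in X^n$ at which no non-empty subsum of $\sum_i c_i\mathbf{a}^{\mathbf{v}_i}$ vanishes. A non-zero polynomial of degree at most $d$ has at most $d|X|^{n-1}$ zeros in $X^n$, by the Schwartz--Zippel lemma. Hence
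\[ |X^n \setminus \mathcal{G}| \leq 2^l d|X|^{n-1} . \]

Fix $a_0 \in A$ and $m \in \F$, and suppose that $\mathbf{a} \in \mathcal{G}$ satisfies $F(\mathbf{a}) = m$. Then $m \neq F(\mathbf{0})$. Let $d_i$ be the degree of $\mathbf{x}^{\mathbf{v}_i}$. The elements $z_i = a_0^{d-d_i}\mathbf{a}^{\mathbf{v}_i}$ lie in $E$, and they form a non-degenerate solution of
\[ \sum_{i=1}^{l} \frac{c_i a_0^{d_i-d}}{m - F(\mathbf{0})}\, z_i = 1 . \]
By Theorem \ref{sub}, there are at most $K^{O_{d,n,\eps}(1)}$ possibilities for $(z_1,\dots,z_l)$.

Since $F$ is non-degenerate, some $n$ of the $\mathbf{v}_i$ generate a sublattice $\Lambda$ of finite index in $\Z^n$. By Hadamard's inequality this index is at most $d^n$. If $\mathbf{a}$ and $\mathbf{a}'$ give the same $z_i$, then their coordinatewise quotient defines a homomorphism $\Z^n/\Lambda \to \F^\times$, and there are at most $d^n$ such homomorphisms. So $F$ takes each value at most $K^{O_{d,n,\eps}(1)}$ times on $\mathcal{G}$, which is the second assertion.

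If $|X| \geq 2^{l+1}d$, then $|\mathcal{G}| \geq |X|^n/2$, and the first assertion follows. Otherwise it is trivial once $C$ is large, because $K \geq 2$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We prove a more general statement, which is the analogue of \cite[Theorem 1.4]{Mu} and is obtained by the same pigeonholing. Taking $F = (x_1+u)\cdots(x_n+u)$ in it gives unbounded expansion for products and shifted products, which Hanson, Roche-Newton and Zhelezov \cite{HRZ} proved over $\Q$.

\begin{Proposition} \label{unb}
Let $d,n \in \N$ and $\gamma,\eps>0$. There exist $k \in \N$ and $C>0$ such that, for any $N \geq 2$, the following holds for all but at most $\exp(C(\log N)^{2+\eps})$ primes $p$. If $\F$ has characteristic $p$, if $F \in \F[x_1,\dots,x_n]$ is non-degenerate of degree at most $d$, and if $A \subseteq \F$ has $|A| \leq N$, then
\[ |A^{(k)}| + |F(A,\dots,A)| \gg_{d,n,\eps} |A|^{n-\gamma} . \]
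\end{Proposition}

\begin{proof}
Let $C_0 \geq 1$ be the constant from Theorem \ref{er}, and put $j = \lceil C_0 n/\gamma \rceil$ and $k = 2^j$. We exclude the primes arising from Theorem \ref{er} with parameters $N^n$ and $K$, for every power of two $K$ with $2 \leq K \leq 2N^n$. There are at most $\exp(O_{d,n,\eps}((\log N)^{2+\eps}))$ such primes.

We may assume that $0 \notin A$, that $|A| \geq 2$, and that $|A^{(k)}| < |A|^n$. The product of the $j$ ratios $|A^{(2^{i+1})}|/|A^{(2^i)}|$, for $0 \leq i<j$, is less than $|A|^n$. Hence one of the sets $E = A^{(2^i)}$ satisfies
\[ |E \cdot E| \leq |A|^{n/j}|E| \quad \text{and} \quad |E| \leq N^n . \]
Let $K$ be the power of two with $|A|^{n/j} < K \leq 2|A|^{n/j}$. The set $E$ contains a dilate $X = \lambda A$ with $\lambda \neq 0$, and the polynomial $F(\lambda^{-1}\mathbf{x})$ is non-degenerate. Applying Theorem \ref{er} to this polynomial and to $X \subseteq E$, we obtain
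\[ |F(A,\dots,A)| \geq K^{-C_0}|A|^n \geq 2^{-C_0}|A|^{n-\gamma} . \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{unb} with $d = \gamma = 1$, $n = b+1$ and $F = x_1+\dots+x_{b+1}$. Increasing $k$ if necessary, we may assume that $k \geq b+1$. Let $\mathcal{E}_i$ be the set of primes excluded when $N = 2^i$. For $x \geq 2$, let $i(x)$ be the least integer with $2^{i(x)} \geq \exp((\log x)^{1/2-\eps})$, and define
\[ \mathcal{P} = \{ p : p \in \mathcal{E}_{i(p)} \} . \]
If $p \notin \mathcal{P}$ and $|A| \leq \exp((\log p)^{1/2-\eps})$, then $|kA| + |A^{(k)}| \gg_{b,\eps} |A|^b$. Finally,
\[ |\mathcal{P} \cap [1,x]| \leq \sum_{i \leq i(x)} |\mathcal{E}_i| \leq i(x)\exp\big(C\, i(x)^{2+\eps}\big) \ll_{b,\eps} \exp((\log x)^{1-\eps}), \]
because $(1/2-\eps)(2+\eps) < 1-\eps$.
\end{proof}

For sets with few sums, the additive case of Theorem \ref{lift} gives unbounded expansion of product sets with fewer excluded primes. In contrast with \cite{KMS}, the doubling may be as large as a power of $|A|$.

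\begin{Proposition} \label{fs}
Let $b \in \N$ and $\eps>0$. There exist $k \in \N$ and $c,C>0$ such that, for any $N,K \geq 2$, the following holds for all but at most $N^{C(\log 2K)^{1+\eps}}$ primes $p$. If $\F$ has characteristic $p$ and $A \subseteq \F$ satisfies $|A| \leq N$, $|A+A| \leq K|A|$ and $K \leq |A|^c$, then $|A^{(k)}| \gg_{b} |A|^b$.
\end{Proposition}

\begin{proof}
By \cite[Corollary 1.4]{HMS}, there is $k = k(b)$ such that
\begin{equation} \label{cbc}
|kE| + |E^{(k)}| \gg_b |E|^{5b}
\end{equation}
for every finite $E \subseteq \C$. Apply case (i) of Theorem \ref{lift} with $D = 2^{k+1}$, let $C$ be the resulting constant, and put $c = \min\{1/(2C), 1/k\}$. The set $B$ provided by that theorem has $|B| \geq |A|^{1/2}$, and Lemma \ref{pr}(i) gives $|kB| \leq K^k|A| \leq |B|^4$.

Fix $a \in B$, let $\iota$ be a $D$-lift of $(B-B) \cup \{a\}$, and set
\[ E = \{ \iota(a) + \iota(x-a) : x \in B \} . \]
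The polynomials
\[ \sum_{i=1}^k x_i - \sum_{i=1}^k x_{k+i} \quad \text{and} \quad \prod_{i=1}^k (x_0+x_i) - \prod_{i=1}^k (x_0+x_{k+i}) \]
are $D$-simple. Therefore $|E| = |B|$, $|kE| = |kB|$ and $|E^{(k)}| = |B^{(k)}|$. When $|A|$ is large in terms of $b$, inequality \eqref{cbc} now yields $|B^{(k)}| \gg_b |B|^{5b} \geq |A|^b$. For bounded $|A|$ there is nothing to prove.
\end{proof}

\end{document}
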